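\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\mon}{\mathbf{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\title[Sets lacking $x,x+y,x+2y,x+y^2$]{A polylogarithmic bound for sets lacking\\ $x,\ x+y,\ x+2y,\ x+y^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

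\begin{document}

\begin{abstract}
We prove that a subset of $\{1,\ldots,N\}$ with no configuration $x,x+y,x+2y,x+y^2$, $y\ne0$, has $O(N/(\log N)^c)$ elements for an absolute constant $c>0$. This is the standard example of a nontransferable polynomial progression. We also obtain inverse theorems of the optimal degree for its counting operator over the integers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For $P_1,\ldots,P_m\in\Z[y]$, let $r_{P_1,\ldots,P_m}(N)$ be the maximal cardinality of a subset of $\{1,\ldots,N\}$ with no progression $x,x+P_1(y),\ldots,x+P_m(y)$ in which $y\neq0$. Bergelson and Leibman \cite{BL96} proved that this quantity is $o(N)$ when the constant terms vanish, and Gowers \cite[Problem 11.4]{Gow01} asked for a rate of decay. Our main result is the following.

\begin{thm}\label{main}
There is an absolute constant $c>0$ such that, for $N\geq2$,
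\[
r_{y,2y,y^2}(N)\ll\frac{N}{(\log N)^c}.
\]
\end{thm}

Over the integers, bounds are available for polynomials of distinct degrees \cite{PP24,Pel20}, where they are polylogarithmic \cite{PP22,SW25}, and for arithmetic progressions with polynomial difference \cite{Pre17,PSS23,AS25}. Most recently, Bychawski, G\l owacki and Spyrydonov \cite{BGS26} showed that
\[
r_{y,2y,y^3}(N)\ll N\exp(-(\log\log\log N)^c).
\]
They studied this pattern as a step towards $x,x+y,x+2y,x+y^2$, which they describe as out of reach. The obstacle is the identity
\begin{equation}\label{identity}
(x^2+2x)-2(x+y)^2+(x+2y)^2=2(x+y^2).
\end{equation}
Because of it, no term of the pattern has complexity zero, and the pattern is not transferable in the sense of \cite{AS25}. In prime cyclic groups it was studied by Kuca \cite{Kuc21} and Leng \cite{Len22}. To our knowledge, no quantitative bound for it over the integers has appeared in the literature.

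Theorem \ref{main} settles this case, with a bound of the quality that Green and Tao \cite{GT17} obtained for four-term arithmetic progressions. We do not treat general polynomials, we do not compute $c$, and a gap remains to Behrend's lower bound $N\exp(-O(\sqrt{\log N}))$ \cite{Beh46}.

It is pointed out in \cite{BGS26} that the best possible inverse theorems for our pattern would involve quadratic phases for the first three functions and linear phases for the last. We prove both.

\begin{thm}[Inverse theorems]\label{intro inverse}
There is an absolute constant $C$ with the following property. Let $0<\delta\leq1$ and $H=\exp((2+\log(1/\delta))^C)$. Suppose that $f_0,f_1,f_2,f_3\colon\Z\to\C$ are $1$-bounded, supported on $[N]$, and satisfy
\[
\Big|\sum_{x\in\Z}\sum_{y\geq1}f_0(x)f_1(x+y)f_2(x+2y)f_3(x+y^2)\Big|\geq\delta N^{3/2}.
\]
Then $\sup_\xi|\sum_xf_3(x)e(\xi x)|\geq N/H$. Moreover, for each $i\in\{0,1,2\}$ there is an integer $N'\geq N^{1/2}/H$ such that
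\[
\sum_x\sup_{\theta,\xi}\Big|\sum_{z\in[N']}f_i(x+z)e(\theta z^2+\xi z)\Big|\geq\frac{NN'}{H}.
\]
\end{thm}

\subsection{Notation}
We write $[R]=\{1,\ldots,\lfloor R\rfloor\}$, $s[R]=\{sn:n\in[R]\}$, $\T=\R/\Z$ and $e(t)=e^{2\pi it}$. The norm $\|\cdot\|$ on $\T^d$ is the sup-distance to $0$. To divide an element of $\T^d$ by an integer we first fix a real lift. The symbol $\E$ denotes an average and $\mathcal C$ denotes complex conjugation.

We prove our statements by contradiction, so we work with a sequence of counterexamples indexed by $K\to\infty$, passing to subsequences when needed. Each comes with a parameter $D\geq K$. Implied constants do not depend on $K$, and they are uniform over any family of objects being discussed. We call a quantity
\begin{itemize}
\item \emph{mild} if its absolute value is at most $e^{O(D)}$;
\item \emph{moderate} if its absolute value is at most $\exp(D^{O(1)})$;
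\item \emph{substantial} if its reciprocal is moderate;
\item \emph{negligible} if it is $O(\exp(-D^C))$ for every fixed $C$.
\end{itemize}
A subset is substantial or negligible if its relative density is. We write $X\approx Y$ if $X-Y=O(e^{-cD})$ for some fixed $c>0$, and $X\lesssim Y$ for the one-sided version.

A \emph{moderate trigonometric polynomial} has moderately many terms and moderate coefficients. On a torus of dimension $D^{O(1)}$, a function of moderate Lipschitz norm can be approximated uniformly, to any prescribed substantial accuracy, by such a polynomial with moderate frequencies.

\subsection{Outline of the argument}

\subsubsection{Density increment}
We measure the density $\alpha$ of a set with respect to a weight $F(\Theta x,\Theta x^2)$, $\Theta\in\T^D$, on a progression of difference $q$ and length $N$. As in \cite{HB87,Sze90,PP22}, we increase $\alpha$ by a constant factor, so there are $O(\log(1/\alpha))$ steps. At each step we can afford to multiply $D$ by a constant, to replace $q$ by $q^{O(1)}\exp(D^{O(1)})$, and to replace $N$ by a power of $N$. We cannot afford to replace $D$ by $D^2$. The main task is therefore to ensure that losses polynomial in $D$ affect only the modulus. The principle that auxiliary complexity must not feed back into the iteration is also central to the recent work \cite{OAI26} on arithmetic progressions. We use no results from that paper.

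\subsubsection{The inverse theorems}
We combine the box-norm control of Kravitz, Kuca and Leng \cite{KKL24}, the inverse theorem of Leng, Sah and Sawhney \cite{LSS24}, and Leng's equidistribution theorem \cite{Len23}. We reduce the nilpotency step one unit at a time, as in \cite{AS25}, and pass from dual functions back to the original ones by the device called stashing in \cite{Man21}. It follows that the weighted dual function $\cD$ of the last term is close to a trigonometric polynomial with $\exp(D^{O(1)})$ terms.

\subsubsection{Almost periodicity of the dual function}
That is far too many frequencies. However, a random set of $O(\log H)$ shifts imitates a given average at $H$ prescribed frequencies, as in the theorem of Alon and Roichman \cite{AR94}. We apply this observation to each direction of a box norm, and deduce that $\cD$ is locally almost periodic along Bohr sets of rank $D^{O(1)}$. Sampling was used to obtain almost periodicity, in a different way, by Croot and Sisask \cite{CS10}.

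\subsubsection{Three-term progressions with quadratic weights}
By \eqref{identity}, an average of $\cD$ over a Bohr set counts three-term progressions weighted by quadratic phases. After a change of modulus, these phases equidistribute in a torus. We then argue as Bourgain \cite{Bou99} did for Roth's theorem. The Bessel inequality that we use does not depend on the dimension of the torus, and this step produces weights of rank only $O(D)$.

\section{Results regarding weights and exponential sums}

Let $\mathcal G$ be a product of a discrete abelian group and a torus. A \emph{gauge of dimension $d$} on $\mathcal G$ is a function $|t|=\dist(\psi(t),0)$, where $\psi$ is a continuous homomorphism into the quotient of a $d$-dimensional normed space by a closed subgroup. Positive linear combinations of gauges are gauges.

\begin{lem}\label{gauge}
Let $|\cdot|$ be a gauge of dimension $d$ with $e^{-|t|}$ integrable, and let $\mu$ be the probability density proportional to $e^{-|t|}$. Then
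\begin{enumerate}
\item[(i)] $\int e^{-|t|/2}\,dt\leq5^d\int e^{-|t|}\,dt$;
\item[(ii)] $\E_\mu e^{\lambda|t|}\leq25^{\lambda d}$ for $0\leq\lambda\leq1/2$, and $\E_\mu|t|\leq4d$;
\item[(iii)] $\|\mu(\cdot+t)-\mu\|_1\leq2|t|$.
\end{enumerate}
\end{lem}

\begin{proof}
A $\rho$-separated subset of $\{|t|<2\rho\}$ has at most $5^d$ elements, by comparing volumes in the normed space. Hence doubling a ball multiplies its measure by at most $5^d$, which gives (i). Part (ii) follows by Jensen's inequality, and (iii) follows from $\mu(x+t)\geq(1-|t|)\mu(x)$.
\end{proof}

By iterating (i), we see that multiplying a gauge of dimension $D^{O(1)}$ by a moderate number changes its normalizing constant by a moderate factor.

A variable ranging over $s[V]$ has \emph{type} $(s,V)$. We always assume that $1/V$ is negligible. The type of a monomial is the product of the types of its factors. A frequency $\xi\in\T$ is \emph{major} for $(s,V)$ if $V\|rs\xi\|$ is moderate for some moderate integer $r\geq1$. The following facts are standard; see \cite[Lemma 3.2 and Section 4]{GT12}, and \cite{Len23} for several variables.

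\begin{lem}\label{weyl}
\begin{enumerate}
\item[(i)] (Weyl) Let $p$ be a real polynomial of bounded degree in boundedly many variables. If $\E e(p)$ is substantial, then the coefficient of every nonconstant monomial is major for the type of that monomial.
\item[(ii)] (Vinogradov) If $\xi n$ lies in an arc of length $\eta\leq\delta/2$ for at least $\delta V$ values $n\in[V]$, then $\|r\xi\|\ll\eta\delta^{-O(1)}/V$ for some $1\leq r\ll\delta^{-O(1)}$.
\end{enumerate}
\end{lem}

\begin{defi}
A vector $\theta\in\T^d$ is \emph{regular} for $(s,V)$, with connected subtorus $T$, if $V\dist(s\theta,T)$ is negligible and $k\cdot\theta$ is not major for any moderate $k\in\Z^d$ that is nontrivial on $T$.
\end{defi}

\begin{lem}\label{regularize}
Let $\theta\in\T^d$ with $d\leq D^{O(1)}$. Consider boundedly many types $(s_jq^{a_j},V_jM^{b_j})$, where $a_j,b_j\geq1$ are fixed integers and $M\geq\exp(D^{3\sqrt K})$. After multiplying $q$ and dividing $M$ by integers not exceeding $\exp(D^{2\sqrt K})$, we may assume that $\theta$ is regular for all these types.
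\end{lem}

\begin{proof}
Put $R=\exp(D^{\sqrt K})$. For each type $(s,V)$ we keep a list, initially empty, of linearly independent integer vectors with entries at most $R$. Let $T$ be the identity component of their common kernel. We maintain the inequality $\dist(s\theta,T)\leq1/(RV)$.

Suppose that for some type there are $r\leq R$ and a vector $k$ with entries at most $R$, nontrivial on $T$, such that $\|rsk\cdot\theta\|\leq R/V$. Add $k$ to the list, and let $\Delta\leq R^{O(d)}$ be the absolute value of a nonzero maximal minor of the new list. By Cramer's rule, $\Delta rs\theta$ is within $R^{O(d)}/V$ of the new torus. Multiplying $q$ by $\Delta r$ and dividing $M$ by $R^{O(d)}$ restores the inequality for every type. The process stops after $O(d)$ steps.
\end{proof}

\begin{lem}\label{equi}
Let $\mathbf v,\mathbf z$ be tuples of boundedly many variables. Let $\cM$ be a set of monomials of bounded degree, each involving a variable from $\mathbf z$, and let $\theta$ be regular for each $\mon\in\cM$ with torus $T_\mon$. Let $p(\mathbf v,\mathbf z)$ be a torus-valued polynomial of bounded degree in which no monomial from $\cM$ occurs. Suppose that all dimensions are $D^{O(1)}$ and that $\Phi$ has moderate Lipschitz norm. Then
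\[
\E_{\mathbf v}\bigg|\E_{\mathbf z}\Big(\Phi\big((\theta\mon)_{\mon\in\cM},p\big)-\int_{\prod T_\mon}\Phi(t,p)\,dt\Big)\bigg|
\]
is negligible. If every $\mon\in\cM$ also involves a variable from $\mathbf v$, this remains true with any bounded weight $c(\mathbf z)$ in the inner average.
\end{lem}

\begin{proof}
We may assume that $\Phi$ is a character. If it is trivial on $\prod T_\mon$, the difference is negligible pointwise. Otherwise it equals $e(P(\mathbf v,\mathbf z))$, and the coefficient in $P$ of some $\mon\in\cM$ is not major. Apply the Cauchy--Schwarz inequality and Lemma \ref{weyl}(i) to $P(\mathbf v,\mathbf z)-P(\mathbf v,\mathbf z')$. For the weighted statement, duplicate $\mathbf v$ as well.
\end{proof}

\section{Inverse theorems}\label{sec inverse}

In this section $P$ is a progression of difference $q_0$ and length $N$, and $Y=y_0+q[M]$, where $q_0$ divides $q$ and $y_0$. A quantity is \emph{controlled} if it is at most $q^{O(1)}$ times a moderate one. We assume that $y_0/M$ is controlled, that $M$ exceeds every controlled quantity, and that $N\geq M^4$. The letters $B,B'$ denote sufficiently large controlled quantities and $w$ denotes an absolute constant; they may increase from line to line. For $1$-bounded functions put
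\[
\Lambda_Y(f_0,f_1,f_2,f_3)=\E_{x\in P}\E_{y\in Y}f_0(x)f_1(x+y)f_2(x+2y)f_3(x+y^2).
\]

We say that $f$ \emph{correlates locally along $Z$} with a class of $1$-bounded functions if
\[
\E_{u\in P}\sup_\psi|\E_{z\in Z}f(u+z)\psi(z)|
\]
is substantial, the supremum being over the class. This property passes to much shorter subprogressions of $Z$. It also passes back from a substantial subprogression to $Z$, at the cost of multiplying $\psi$ by a linear phase.

A \emph{nilsequence} is a $1$-bounded function $\Phi(g(n)\Gamma)$, where $G/\Gamma$ has bounded degree, dimension $D^{O(1)}$ and moderate complexity, $g$ is a polynomial sequence, and $\Phi$ has moderate Lipschitz norm. We follow the terminology of \cite{Len23}, and use three external results.

\begin{thm}[{\cite[Theorem 1.6]{KKL24}}]\label{KKL}
There is an absolute constant $l$ such that, if $\Lambda_Y(f_0,f_1,f_2,f_3)$ is substantial, then so is
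\[
\E_{u\in P}\ \E_{|h_i^0|,|h_i^1|\leq M^2}\prod_{\iota\in\{0,1\}^l}\mathcal C^{|\iota|}f_3\big(u+q^2(h_1^{\iota_1}+\cdots+h_l^{\iota_l})\big).
\]
\end{thm}

\begin{thm}[{\cite[Theorem 1.2]{LSS24}}]\label{LSS}
For fixed $l$, a $1$-bounded function on an interval with substantial normalized $U^l$-norm has substantial correlation with a nilsequence of degree $l-1$.
\end{thm}

\begin{thm}[{\cite[Theorem 4]{Len23}}]\label{Leng}
Let $\Phi(g(\mathbf n)\Gamma)$ be a nilsequence of step $t$ in boundedly many variables, and let $\Phi$ have a nonzero moderate frequency $\xi$ on the last term $G_{(t)}$ of the lower central series. Suppose that its average over a box, whose sides exceed every moderate quantity, is substantial. Then there are at most $\dim G$ horizontal characters $\eta$ of moderate size such that each $\eta\circ g$ has moderate $C^\infty$-norm on the box, and $\xi([v_1,\ldots,v_t])=0$ for all $v_1,\ldots,v_t$ in their common kernel.
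\end{thm}

We also use the standard factorization that accompanies Theorem \ref{Leng}; see \cite[Appendix A]{Len23} and \cite[Appendix B]{LSS24}. If some horizontal characters $\eta$ of moderate size have moderate $\|\eta\circ g\|_{C^\infty}$, then $g=g_{\rm sm}g'g_{\rm rat}$. Here $g'$ takes values in their common kernel, $g_{\rm sm}$ is smooth, and $g_{\rm rat}$ is rational and periodic modulo $\Gamma$, all with moderate parameters.

\subsection{The dual function}

\begin{prop}\label{dual linear}
If $\Lambda_Y(f_0,f_1,f_2,f_3)$ is substantial, then
\[
F(u)=\E_{y\in Y}f_0(u-y^2)f_1(u-y^2+y)f_2(u-y^2+2y)
\]
correlates locally with linear phases along $q^w[M^2/B]$.
\end{prop}

\begin{proof}
By the Cauchy--Schwarz inequality, $\Lambda_Y(f_0,f_1,f_2,\overline F)$ is substantial. By Theorem \ref{KKL} and the Gowers--Cauchy--Schwarz inequality, $F$ has substantial $U^l$-norm on a substantial proportion of the translates of $q^2[O(M^2)]$. By Theorem \ref{LSS}, it correlates locally with nilsequences. It suffices to show that local correlation with step $t$ along $s[V]$, where $s=q^w$ and $V=M^2/B$, implies local correlation with step $t-1$ along another progression of this form. Here step $0$ means linear phases.

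Fix $u$ for which $\E_{n\in[V]}F(u+sn)\Phi(g(n)\Gamma)$ is substantial. By Fourier expansion, $\Phi$ may be assumed to have a moderate frequency $\xi$ on $G_{(t)}$. If $\xi=0$, we pass to $G/G_{(t)}$. Otherwise expand $F$, writing $y=y_0+qm$ and $x=u+sn-y^2$. The shift $(x,y)\mapsto(x-isk_i,y+sk_i)$ preserves $f_i(x+iy)$. For $|k_i|\leq M/B'$, it preserves the range of $(n,m)$ up to any prescribed substantial error. Three applications of the Cauchy--Schwarz inequality show that
\begin{equation}\label{eight}
\E_{n,m,k}\prod_{\iota\in\{0,1\}^3}\mathcal C^{|\iota|}\Phi(g(n_\iota)\Gamma),\qquad
n_\iota=n+\sum_{i=0}^2\iota_i(2y-i)k_i+s(\iota\cdot k)^2,
\end{equation}
is substantial, where each $k_i$ ranges over an interval of length $M/B'$ containing $0$. Call a polynomial $p(n)=\sum p_jn^j$ \emph{slow in degree $j$} if $\|rq^{O(1)}p_j\|\leq B/M^{2j}$ for some moderate $r\geq1$.

Suppose first that $t\geq2$. Apply Theorem \ref{Leng} to \eqref{eight} on $G^8$. For each resulting character $\eta=(\eta_\iota)_\iota$, define characters of $G$ by
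\[
\eta'=\sum_{\iota_0=\iota_1=1}\eta_\iota,\qquad\eta''=\sum_{\iota_2=1}\eta_\iota.
\]
With $p=\eta'\circ g$, the coefficient of $k_0k_1$ in $\sum_\iota\eta_\iota(g(n_\iota))$ is
\[
2s\,p'(n)+2y(2y-1)\,p''(n).
\]
Its terms in $m^2$ show that $p$ is slow in every degree $j\geq2$. Its constant term then shows that $p$ is slow in degree $1$. Likewise, with $p=\eta''\circ g$, the coefficient of $k_2$ is $(2y-2)p'(n)$, so this polynomial is slow in every positive degree.

Let $G'$ be the common kernel of all $\eta'$ and $\eta''$, and let $v_1,\ldots,v_t\in G'$. Place $v_1$ at the vertices with $\iota_0=\iota_1=1$ and the identity elsewhere. For $j\geq2$, place $v_j$ at the vertices with $\iota_2=1$.  These elements of $G^8$ are annihilated by every $\eta$. Their commutator is $[v_1,\ldots,v_t]$ at the vertex $(1,1,1)$ and is trivial elsewhere. Hence $\xi$ vanishes on $G'_{(t)}$.

Split $[V]$ into progressions of difference $q^{O(1)}$ and length $M^2/B$, for a larger $B$. On each of them, moderate multiples of all $\eta'\circ g$ and $\eta''\circ g$ have $C^\infty$-norm at most $1$. Factorize $g$ there, and freeze $g_{\rm sm}$ and $g_{\rm rat}\Gamma$ on substantial subprogressions. What remains is a nilsequence on $G'/G'_{(t)}$, which has step at most $t-1$. The correlation with $F$ persists on a substantial proportion of the progressions, as required.

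If $t=1$, we may take the nilsequence to be $e(p(n))$. The coefficient of $k_0k_1k_2$ in the phase in \eqref{eight} is, up to sign,
\[
2y(2y-1)(2y-2)\,p'''(n)+6s(2y-1)\,p''(n).
\]
Apply Lemma \ref{weyl}(i) to the terms in $m^3$ and then to those in $m$. We find that $p$ is slow in every degree $j\geq2$. Thus $e(p)$ is close to a linear phase on subprogressions of the required form.
\end{proof}

\subsection{Inverse theorem for $f_0$, $f_1$ and $f_2$}

Suppose that $\Lambda_Y(f_0,f_1,f_2,f_3)$ is substantial. Let $\xi(u)$ be the frequency given by Proposition \ref{dual linear} on $u+Z$, where $Z=q^w[M^2/B]$. Expand $F$, and shift $x$ and $y$ by elements of $X=q^w[M/B']$. This shows that
\begin{equation}\label{localized}
\E_{\substack{u\in P,\ z\in Z\\ y\in Y}}\Big|\E_{x',y'\in X}\,e\big(\xi(u)(x'+2yy'+y'^2)\big)\prod_{i=0}^2f_i\big(x+x'+i(y+y')\big)\Big|
\end{equation}
is substantial, where $x=u+z-y^2$.

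\begin{prop}\label{first three}
If $\Lambda_Y(f_0,f_1,f_2,f_3)$ is substantial, then each of $f_0,f_1,f_2$ correlates locally with quadratic phases along $q^w[M/B]$.
\end{prop}

\begin{proof}
Every real quadratic polynomial in $(x',y')$ is a sum of quadratic polynomials in $x'$, $x'+y'$ and $x'+2y'$. The phase in \eqref{localized} can therefore be absorbed into the three functions. Now apply the Fourier inverse theorem for three-term progressions, for instance \cite[Lemma 5.2]{BGS26}.
\end{proof}

\subsection{Inverse theorem for $f_3$}

\begin{prop}\label{last}
If $\Lambda_Y(f_0,f_1,f_2,f_3)$ is substantial, then $f_3$ correlates locally with linear phases along $q^w[M^2/B]$.
\end{prop}

\begin{proof}
For $i=0,1,2$ in turn, replace $f_i$ by the conjugate of its dual function, apply Proposition \ref{first three}, and replace $f_i$ by the resulting piecewise quadratic phase. The operator remains substantial, and $f_3$ is unchanged.

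Split $P$ into blocks $I$, and $Y$ into progressions $Y'$, all of difference $q^w$ and length $M/B'$. If $B'$ is large enough, then on nearly every box $I\times Y'$ the product of the first three functions is $e(p_I(x,y))$ with $p_I$ quadratic. Given $Y'$, call $I$ \emph{good} if this holds and
\[
\E_{(x,y)\in I\times Y'}e(p_I(x,y))f_3(x+y^2)
\]
is substantial. For a substantial proportion of the $Y'$, a substantial proportion of the blocks are good. Fix such a $Y'$. Set $f_0=0$ off the good blocks, and multiply it by a suitable unimodular constant on each good block. Then $\Lambda_{Y'}$ is substantial, so we may apply \eqref{localized} with $Y'$ in place of $Y$.

For each $(u,y)$, let $\Omega$ be the union of the blocks meeting $u+Z-y^2$. This is a progression of length at least $M^2/B$. For a substantial proportion of $(u,y)$, a substantial proportion of the blocks $I\subseteq\Omega$ are good and have the following property: the quadratic polynomial
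\[
(x_1,y_1)\mapsto p_I(x_1,y_1)+\xi(u)(x_1+y_1^2)
\]
has a substantial exponential sum on a translate of $X^2$ inside $I\times Y'$. By Lemma \ref{weyl}(i), this polynomial is then nearly constant modulo $1$ on every sub-box of $I\times Y'$ with difference $rq^{O(1)}$ and sides $M/B$. Here $B$ is larger than before, and by pigeonholing the moderate integer $r$ is independent of $I$.

Since these blocks are good, the function $f(x)=f_3(x)e(-\xi(u)x)$ has
\[
\E_{x\in\Omega}|\E_{y_1\in Y''}f(x+y_1^2)|
\]
substantial for a substantial proportion of the corresponding subprogressions $Y''\subseteq Y'$. We may take $Y''$ so short that only the values of $f$ on a translate of $\Omega$, enlarged by a factor of three, occur here. Restrict $f$ to this set. By Plancherel's identity and Lemma \ref{weyl}(i), a substantial part of its Fourier mass lies on frequencies $\zeta$ with $\|r'q^{O(1)}\zeta\|\leq B/M^2$, for a single moderate $r'$. Hence $f$ has substantial averages on a substantial proportion of the translates of $r'q^{O(1)}[M^2/B']$ in this set. As $u$ varies, these sets cover $P$ uniformly up to a constant factor, and the result follows.
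\end{proof}

\begin{proof}[Proof of Theorem \ref{intro inverse}]
Take a counterexample for each $C=K$, and put $D=K+\log(1/\delta)$. If $N$ is moderate, the conclusions follow from the bound $\sum|f_i|\geq\delta N$. Otherwise apply Propositions \ref{first three} and \ref{last}, with $q=1$ and $Y=[N^{1/2}]$, to the $10N$-periodic extensions of the functions. Controlled quantities are now moderate, and we obtain a contradiction for large $K$.
\end{proof}

\section{Almost periodicity of tame functions}\label{sec tame}

Fix a scale $V$ with $1/V$ negligible, and let $\eps\in(0,1)$ satisfy $1/\eps\leq D^{O(1)}$. A \emph{Bohr measure} is a probability measure $\beta(t)\propto e^{-|t|_\beta}$ on $\Z$, where
\begin{equation}\label{bohr}
|t|_\beta=L\|\gamma t\|+L'|t|/V,\qquad\gamma\in\T^d,\quad d\leq D^{O(1)},
\end{equation}
and $L,L'\geq1$ are moderate. It is \emph{coarse} if $d=O(D)$ and $L$ is mild. A \emph{class} is a set of Bohr measures with uniform bounds on $d,L,L'$.

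We say that $\beta'$ \emph{refines} $\beta$ if $|t|_{\beta'}\geq e^{2D}|t|_\beta$ for all $t$. A probability measure $\pi$ is \emph{$\beta$-smooth} if $\|\pi(\cdot+t)-\pi\|_1\ll|t|_\beta$ for all $t$. By Lemma \ref{gauge}, $\beta$ is itself $\beta$-smooth, and $\E_{t\sim\beta'}|t|_\beta\approx0$ when $\beta'$ refines $\beta$. A $\beta$-smooth measure is therefore almost invariant under shifts drawn from any refinement of $\beta$.

For a bounded real function $f$, a point $z$ and a Bohr measure $\mu$, put
\[
\|f\|_{z,\mu}^2=\E_{x\sim\mu}f(z+x)^2,\qquad
d\sigma_{f,z,\mu}(\xi)=\Big|\sum_xf(z+x)\mu(x)^{1/2}e(\xi x)\Big|^2d\xi.
\]
By Parseval's identity and the smoothness of $\mu$,
\begin{equation}\label{spectral}
\E_{x\sim\mu}f(z+x+t)f(z+x+t')=\int e(\xi(t-t'))\,d\sigma_{f,z,\mu}(\xi)+O(|t|_\mu+|t'|_\mu).
\end{equation}
In particular, $\|f*\nu\|_{z,\mu}^2\approx\int|\widehat\nu|^2\,d\sigma_{f,z,\mu}$ whenever $\E_{t\sim\nu}|t|_\mu\approx0$.

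\begin{defi}
A uniformly bounded family of real functions on $\Z$ is \emph{tame} if the following holds for every moderate $H$. There is a set $\Xi\subseteq\T$ of moderate size such that each member $f$ admits a moderate trigonometric polynomial $f'$, with frequencies in $\Xi$, satisfying $\E_{|x|\leq HV}|f(x)-f'(x)|\leq H^{-2}$. The family is \emph{uniformly tame} if the average can be replaced by a supremum.
\end{defi}

Both properties are preserved under translation by mild multiples of $V$, and under products of boundedly many functions. For products, we approximate one factor at a time, choosing each accuracy in terms of the sup norms of the earlier approximants.

Given a bounded real function $f$, a Bohr measure $\omega$, and refinements $(\beta_z)_{z\in\Z}$ of $\omega$, define the \emph{residual} $\phi$ and the \emph{defect} $\Delta$ by
\begin{align*}
\phi(x)&=\sum_z\omega(z-x)\,\big(f*(\delta_0-\beta_z)*(\delta_0-\beta_z)\big)(x),\\
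\Delta(x)&=\sum_z\omega(z-x)\,\big(f(x)-f*\beta_z(x)\big)^2.
\end{align*}

\begin{lem}\label{residual}
Suppose that $\omega$ refines $\mu$.
\begin{enumerate}
\item[(i)] If $f$ ranges over a tame family, then all residuals and defects, for all choices of $(\beta_z)$, form a tame family. The same holds for uniformly tame families.
\item[(ii)] If $\pi$ is $\mu$-smooth, then $\E_\pi f\phi\approx\E_{z\sim\pi}\|f-f*\beta_z\|^2_{z,\omega}\approx\E_\pi\Delta$.
\item[(iii)] Let $\cB$ be a class of refinements of $\omega$, and let $\beta_*$ be a Bohr measure. We can choose the $\beta_z$ to refine $\beta_*$, and to lie in a class depending only on $\omega,\cB,\beta_*,\eps$, in such a way that
\[
\|\phi*\beta\|_{z,\mu}\ll\eps\qquad\text{for all }z\in\Z,\ \beta\in\cB.
\]
A single choice can serve boundedly many functions $f$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Replace $f$ by its approximants. Since $\omega*\beta_z\leq2\omega$ by Lemma \ref{gauge}(ii), the errors increase by at most a constant factor. We obtain moderate combinations of functions $e(\xi x)(\omega*m)(x)$ with $m$ bounded. It remains to approximate $\omega$ uniformly by a trigonometric polynomial.

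(ii) Replace $\pi(x)\omega(z-x)$ by $\pi(z)\omega(z-x)$ and use \eqref{spectral}, noting that $\widehat{\beta_z}$ is real.

(iii) Write $\sigma=\sigma_{f,z,\omega}$, or the sum of these measures if there are several functions. Start with any common refinement $\beta_z$ of $\omega$ and $\beta_*$. Suppose that some $\beta\in\cB$ satisfies
\[
\sigma\{|\widehat\beta|\geq\eps,\ |1-\widehat{\beta_z}|>\eps\}>\eps^2.
\]
Replace $\beta_z$ by a common refinement $\beta_z'$ of $\beta_z$ and $\beta$. Both $\widehat\beta(1-\widehat{\beta_z'})$ and $\widehat{\beta_z}(1-\widehat{\beta_z'})$ are $\approx0$. Taking $\eps\leq1/2$, as we may, we see that $\sigma\{|1-\widehat{\beta_z}|\leq\eps\}$ increases by at least $\eps^2$. After $O(\eps^{-2})$ steps, therefore, $\int(1-\widehat{\beta_z})^4\widehat\beta^{\,2}\,d\sigma\ll\eps^2$ for all $\beta\in\cB$.

By \eqref{spectral}, the functions $r_z=f*(\delta_0-\beta_z)*(\delta_0-\beta_z)$ then satisfy $\|r_z*\beta\|_{z,\omega}\ll\eps$. Finally, $\phi*\beta(x)\approx\sum_z\omega(z-x)(r_z*\beta)(x)$, and we conclude by Jensen's inequality and the smoothness of $\mu$.
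\end{proof}

For probability measures $\pi,\nu_1,\ldots,\nu_l$, write
\[
U_\phi(\pi;\nu_1,\ldots,\nu_l)=\E_{z\sim\pi}\ \E_{h_i^0,h_i^1\sim\nu_i}\prod_{\iota\in\{0,1\}^l}\phi(z+h_1^{\iota_1}+\cdots+h_l^{\iota_l}).
\]
The next lemma passes from a moderate number of frequencies to a polynomial number.

\begin{lem}[Sampling]\label{sampling}
Fix $l\geq2$ and a uniformly tame family of $1$-bounded functions. Let each of $\mu_1,\ldots,\mu_l$ refine its predecessor, starting from $\mu_0$. There is a class $\cB$ of refinements of any prescribed Bohr measure such that, for every $\phi$ in the family and every $\mu_0$-smooth $\pi$ on $[-V,V]$,
\[
U_\phi(\pi;\mu_1,\ldots,\mu_l)\leq\E_{z\sim\pi}\sup_{\beta\in\cB}\|\phi*\beta\|_{z,\mu_{l-1}}^2+O(\eps).
\]
\end{lem}

\begin{proof}
Let $1\leq j<l$, let $|z|\leq e^DV$, and let $\beta$ refine $\mu_{l-1}$. We find a refinement $\beta'$ of $\beta$, with bounds depending only on those of $\beta$ and on the given data, such that
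\begin{equation}\label{step}
U_\phi(\delta_z;\mu_j,\ldots,\mu_{l-1},\beta)\leq U_\phi(\delta_z*\mu_j;\mu_{j+1},\ldots,\mu_{l-1},\beta')+O(\eps).
\end{equation}
The lemma follows by iterating \eqref{step}, starting with $\beta=\mu_l$.

For $h=(h_i^0,h_i^1)_{j<i<l}$, let $g_h$ be the corresponding product of translates of $\phi$. The left side of \eqref{step} is the average of
\[
\Psi(h)=\E_{t,t'\sim\beta}\big(\E_{x\sim\mu_j}g_h(z+x+t)g_h(z+x+t')\big)^2.
\]
With $\sigma=\sigma_{g_h,z,\mu_j}$, formula \eqref{spectral} gives $\Psi(h)\approx\iint\widehat\beta(\xi-\xi')^2\,d\sigma(\xi)d\sigma(\xi')$. As $\sigma(\T)\leq1$, there is $\xi_h$ with $\Psi(h)\lesssim\int\widehat\beta(\xi-\xi_h)^2\,d\sigma(\xi)$. Suppose that $\beta'$ refines $\beta$ and that $|t|_{\beta'}\geq e^{2D}\|\xi_ht\|$. Then $|\widehat\beta(\xi-\xi_h)|\lesssim|\widehat{\beta'}(\xi-\xi_h)|\approx|\widehat{\beta'}(\xi)|$, and so
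\begin{equation}\label{one h}
\Psi(h)\lesssim\|g_h*\beta'\|^2_{z,\mu_j}.
\end{equation}

There are too many $h$ to include every $\xi_h$ in $\beta'$, so we sample. By tameness there is a union $\mathfrak X$ of moderately many arcs, each of length a moderate multiple of $1/V$, such that $\sigma_{g,z,\mu_j}(\T\setminus\mathfrak X)\leq\eps$ for every product $g$ of at most $2^l$ translates of $\phi$ by $O(e^DV)$. Indeed, $g(z+\cdot)\mu_j^{1/2}$ is close in $\ell^2$ to a trigonometric polynomial restricted to an interval, with frequencies independent of $g$.

For $j<i<l$, let $\mu_i'$ be the empirical measure of $m$ independent samples from $\mu_i$. If $m=D^{O(1)}$ is large enough, then with positive probability all of the following hold.
\begin{enumerate}
\item[(a)] Replacing each $\mu_i$ by $\mu_i'$ changes the average of $\Psi$ by at most $\eps$.
\item[(b)] All samples are at most $e^DV$ in absolute value, and $\E_{t\sim\mu_i'}|t|_{\mu_j}\approx0$.
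\item[(c)] We have $|\widehat{\mu_i'}-\widehat{\mu_i}|\leq\eps$ on $\mathfrak X$.
\end{enumerate}
For (a), the mean square error is $O(1/m)$. For (b), use Markov's inequality. For (c), apply Hoeffding's inequality on a net of moderate size in $\mathfrak X$.

Now let $\beta'$ include the frequencies $\xi_h$ for the at most $m^{2l}$ sampled tuples $h$. By (a) and \eqref{one h}, inequality \eqref{step} holds with $\mu_i'$ in place of $\mu_i$ on the right. As a function of any one $\mu_i'$, that right side is an average of quantities
\[
\|g*\mu_i'\|^2_{z,\mu_j}\approx\int|\widehat{\mu_i'}|^2\,d\sigma_{g,z,\mu_j}.
\]
By (c), we may replace each $\mu_i'$ by $\mu_i$ in turn, at a cost of $O(\eps)$.
\end{proof}

\begin{prop}\label{linear pattern}
Let $\mu$ be a coarse Bohr measure with frequency vector $\gamma$, and let $c_*\leq e^D$ be a positive integer. There are coarse Bohr measures $\omega_1$ and $\omega$, with $\omega$ refining $\omega_1$, which have frequency vector $(\gamma/c_*,1/c_*)$, have parameters depending only on those of $\mu$, and have the following property.

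For every tame family there is a class $\cB$ of refinements of $\omega$ such that, if a bounded function $\phi$ satisfies $\|\phi*\beta\|_{z,\omega_1}\ll\eps$ for all $z$ and all $\beta\in\cB$, then
\[
\E_{z\sim\pi}\E_{t\sim\mu}\,\phi(z)\prod_{i=1}^7\phi_i(z+c_it)=O(\eps).
\]
Here the $\phi_i$ are any members of the family, the $c_i$ are any divisors of $c_*$, of either sign, and $\pi$ is any $\mu$-smooth measure on $[-V,V]$.
\end{prop}

\begin{proof}
Let $\mu_1,\ldots,\mu_7,\omega_1,\omega$ have the stated frequency vector, with both parameters multiplied by $e^{4D}$ at each step. If $h\sim\mu_i$, then $c_*$ divides $h$ except with negligible probability, and $|h/c_i|_\mu\approx0$ on average. Put $F(z)=\E_{t\sim\mu}\prod_i\phi_i(z+c_it)$. Substitute $z\mapsto z+\sum h_i$ and $t\mapsto t-\sum h_i/c_i$, which makes the $i$th factor independent of $h_i$. Seven applications of the Cauchy--Schwarz inequality give, for every bounded real $\psi$,
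\begin{equation}\label{neumann}
|\E_\pi F\psi|^{128}\ll U_\psi(\pi;\mu_1,\ldots,\mu_7)+e^{-D}.
\end{equation}

The functions $F$ form a \emph{uniformly} tame family. Indeed, for fixed $z$ the law of $z+c_it$ is bounded by a moderate multiple of $1/V$, so an average error in $\phi_i$ becomes a uniform error in $F$. By Lemma \ref{residual}(i), their residuals with respect to $\omega_1$ are also uniformly tame. Apply Lemma \ref{sampling} to these residuals, and then Lemma \ref{residual}(iii), both with accuracy $\eps^{256}$. We obtain refinements $\beta_z$ of $\omega$, in a class $\cB$ independent of $F$, whose residual $\psi$ satisfies $U_\psi\ll\eps^{256}$. By \eqref{neumann} and Lemma \ref{residual}(ii),
\[
\E_{z\sim\pi}\|F-F*\beta_z\|^2_{z,\omega_1}\ll\eps^2.
\]
Consequently
\[
\E_\pi\phi F=\E_{z\sim\pi}\E_{x\sim\omega_1}(\phi*\beta_z)(z+x)F(z+x)+O(\eps)=O(\eps).\qedhere
\]
\end{proof}

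\section{The weighted counting operator}\label{sec weighted}

A \emph{cell of complexity $D$} is a function $\chi(x)=F(\Theta x,\Theta x^2)$, where $\Theta\in\T^d$, $d\leq D$, $F>0$, and $\log F$ is $e^D$-Lipschitz. The \emph{density} of $A\subseteq\Z$ with respect to $\chi$ on a progression $P$ is $\sum_P1_A\chi/\sum_P\chi$. Note that $F(p(x))$ is a cell of complexity $O(D)$ whenever $p\colon\Z\to\T^{O(D)}$ is a quadratic polynomial and $\log F$ has mild Lipschitz constant.

\begin{thm}[Density increment]\label{increment}
There is an absolute constant $C\geq2$ with the following property. Let $A\subseteq\Z$ contain no configuration $x,x+y,x+2y,x+y^2$ with $y>0$. Suppose that $A$ has density at least $\alpha>0$ with respect to a cell of complexity $D\geq(2/\alpha)^C$, on a progression of difference $q_0$ and length $N\geq(q_0\exp(D^C))^C$. Then $A$ has density at least $1.1\alpha$ with respect to a cell of complexity $CD$, on a progression of difference at most $q_0^C\exp(D^C)$ and length at least $N^{1/C}$.
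\end{thm}

The proof occupies Sections \ref{sec weighted}--\ref{sec increment}. Suppose that for each $K$ the statement fails with $C=K$, and put $\alpha'=1.1\alpha$. Then
\begin{equation}\label{spread}
\sum_{x\in P'}1_A(x)\chi'(x)\leq\alpha'\sum_{x\in P'}\chi'(x)
\end{equation}
for every cell $\chi'$ of complexity $O(D)$ and every progression $P'$ of length at least $N^{1/200}$ and difference at most $(q_0\exp(D^{2\sqrt K}))^{O(1)}$. All moduli used below obey this bound, which is $N^{o(1)}$. From now on $\eps=(\alpha/2)^{O(1)}$, so that every fixed power of $1/\eps$ is $o(D)$.

\subsection{Normalizing the cell}
Apply Lemma \ref{regularize} to the type $(q_0^2,N^2)$, partition the given progression accordingly, and pass to a part $P$ on which the density is at least $\alpha$. Let $x_0\in P$ maximize the cell $\chi$. Then
\[
\chi(x_0+t)\geq\chi(x_0)\exp\big(-e^D(\|\Theta t\|+\|2x_0\Theta t\|+\|\Theta t^2\|)\big).
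\]
By Lemmas \ref{equi} and \ref{gauge}, the exponential has substantial average over $t\in P-x_0$. Hence, after normalizing so that $\E_P\chi=1$, the maximum of $\chi$ on $P$ is moderate. Truncate $F$ at this maximum, add $e^{-D}$, and translate $P$.

We may now assume that $P=q_0[N]$, that $\chi(x)=F(\Theta x,\Theta x^2)$ has complexity $O(D)$, that $F$ and $1/F$ are moderate, and that
\[
\E_P\chi=1,\qquad\alpha\lesssim\E_P\chi1_A.
\]

\subsection{The variables}
Let $w\geq1$ be the constant in Proposition \ref{last}. We use variables
\[
x\in P,\quad y\in Y=q[M^{20}],\quad h\in q^w[M^{16}],\quad z\in q^{w+1}[M^{36}],\quad v\in q^w[M^{37}].
\]
Start from $q=q_0$ and $M=\lfloor N^{1/100}\rfloor$. By Lemma \ref{regularize}, we may arrange that $\Theta$ is regular for $\mon$ and for $x\mon$, for every nonconstant monomial $\mon$ in $y,h,z,v$ of degree at most $4$. Denote the tori by $T_\mon$ and $T_{x\mon}$.

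For a sufficiently large mild $L$, define
\begin{align*}
\nu(x,y)&=Z^{-1}\exp\big(-L\|\Theta y\|-L\|\Theta xy\|-L^2\|\Theta y^2\|\big),\\
\overline\chi(x)&=\int_{T_{xy^2}}F(\Theta x,\Theta x^2+t)\,dt,\qquad W(x,y)=\frac{\chi(x)}{\overline\chi(x)}\,\nu(x,y),
\end{align*}
where $Z$ is the integral of the exponential over $T_y\times T_{xy}\times T_{y^2}$. The weight $W$ involves only \emph{quadratic} phases in $(x,y)$. The weighted dual function is
\[
\cD(f_0,f_1,f_2)(u)=\E_{y\in Y}W(x,y)f_0(x)f_1(x+y)f_2(x+2y),\qquad x=u-y^2.
\]

\begin{lem}\label{flat}
The quantity $\E_P|\cD(1,1,1)-1|$ is negligible. Moreover, for $i\in\{0,1,2\}$ and bounded $f$,
\[
\E_{x\in P}\E_{y\in Y}W(x,y)\chi(x+y^2)f(x+iy)\approx\E_P\chi f.
\]
\end{lem}

\begin{proof}
In the variables $(u,y)$, the monomial $uy^2$ occurs in $W(u-y^2,y)$ only through the factor $\chi/\overline\chi$. By Lemma \ref{equi}, we may replace that factor by $1$. We may then integrate $\Theta uy$ over $T_{xy}$. Since $y^2\in P$, the point $\Theta y^3$ is at negligible distance from $T_{xy}$, so this integration removes the shift by $\Theta y^3$. Integrating the two remaining phases gives $1$.

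For the second claim, put $x'=x+iy$. The monomial $x'y^2$ occurs only in $\chi(x+y^2)$, which we may therefore replace by $\overline\chi(x+y^2)$. The point $\Theta(2x+y^2)y^2$ is at negligible distance from $T_{xy^2}$. Up to a negligible error, the resulting weight is thus
\[
\chi(x')\nu(x',y)\exp\Big(O\big(L^{1/2}\|\Theta y\|+L^{1/2}\|\Theta x'y\|+L\|\Theta y^2\|\big)\Big).
\]
By Lemmas \ref{equi} and \ref{gauge}(ii), its average over $y$ is $(1+O(e^{-D}))\chi(x')$ for all $x'$ outside a negligible set.
\end{proof}

\begin{lem}\label{tame dual}
For bounded $f_0,f_1,f_2$ and moderate $H$, there is a function $\cD'$ satisfying $\E_P|\cD(f_0,f_1,f_2)-\cD'|\leq1/H$ that is a moderate trigonometric polynomial on each part of a partition of $P$ into progressions of difference $q^w$ and length $\asymp M^{38}$.
\end{lem}

\begin{proof}
Expand $W$ into characters and absorb these into the $f_i$. It suffices to treat the unweighted dual function $F_*$. Let $\|f\|_*$ be the average over the parts of the largest normalized Fourier coefficient of $f$ on that part. By Proposition \ref{last}, applied with $M^{20}$ in place of $M$, there is a moderate $H'$ such that $|\E_PF_*f|\leq1/H+H'\|f\|_*$ for all $1$-bounded $f$. By the minimax theorem, $F_*$ is within $1/H$ in $L^1$ of a function which, on each part, is a combination of linear phases with coefficients of total size $O(H')$. Random sampling reduces the number of phases to a moderate one.
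\end{proof}

\section{Almost periodicity of the dual function}

Put $V=q^{w+1}M^{36}$. A Bohr measure on $s\Z$ is defined by restricting \eqref{bohr} to multiples of $s$. The results of Section \ref{sec tame} apply on each residue class modulo $s$, after dividing by $s$.

Our first lemma says that the multiples of a typical large integer behave like the multiples of its smooth part.

\begin{lem}\label{smooth part}
Let $\cH_0\subseteq[M^{16}]$ be substantial, let $\Xi\subseteq\T$ have moderate size, and let $H$ and $c_*$ be moderate positive integers. There are a moderate $g$ and a substantial set $\cH\subseteq\cH_0\cap g\Z$ such that, for all $n\in\cH$ and $\xi\in\Xi+(gc_*)^{-1}\Z$,
\[
\E_{m\in[M^{20}]}e(\xi nm)=\E_{t\in[nM^{20}/g]}e(\xi gt)+O(1/H).
\]
\end{lem}

\begin{proof}
By Lemma \ref{weyl}(ii), we may discard at most half of $\cH_0$ so that the following holds for the remaining $n$, with a moderate $H'\geq c_*+2$. If $\xi_0\in\Xi$ and $\|c_*\xi_0n\|\leq c_*H/M^{20}$, then $\xi_0$ is within $H'/M^{36}$ of a fraction with denominator at most $H'$. By Rankin's bound, the proportion of $n$ whose $H'$-smooth part exceeds $X$ is at most
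\[
X^{-1/\log H'}\prod_{p\leq H'}(1-p^{-1+1/\log H'})^{-1}\ll X^{-1/\log H'}(\log H')^{O(1)}.
\]
We can therefore find a substantial set $\cH$ on which the smooth part is a fixed moderate integer $g$.

Write $n=gn'$. If $\|\xi n\|>H/M^{20}$, both averages are $O(1/H)$. Otherwise $\xi g$ is within $gH'/M^{36}$ of a fraction whose denominator is moderate and coprime to $n'$. Since $\|\xi gn'\|\leq H/M^{20}$, this fraction is an integer. The two averages then differ negligibly.
\end{proof}

\begin{prop}\label{periodic}
Consider boundedly many functions $\cD=\cD(f_0,f_1,f_2)$ with bounded real inputs. For all $a\in P$ outside a set of relative density $e^{-D}/\max\chi$, there are
\begin{itemize}
\item a moderate multiple $s$ of $q^{w+1}$,
\item a coarse Bohr measure $\omega$ on $s\Z$, and
\item Bohr measures $(\beta_z)_{z\in\Z}$ on $s\Z$, lying in one class,
\end{itemize}
such that each of these functions satisfies
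\[
\sum_{u\in a+q^w[M^{37}]}\chi(u)\sum_z\omega(z-u)\,|\cD(u)-\cD*\beta_z(u)|\ll\eps\sum_{u\in a+q^w[M^{37}]}\chi(u).
\]
\end{prop}

\begin{proof}
\emph{Step 1: the base point.}
Outside a negligible set of $a$, the vector $\theta=(\Theta,a\Theta)$ is regular for each of our monomials $\mon$ in $y,h,z,v$, with torus $T_\mon\times T_{x\mon}$. Indeed, suppose that $k_0\cdot\Theta+ak_1\cdot\Theta$ is major for a substantial set of $a$. Lemma \ref{weyl}(ii) shows that $k_1$ is trivial on $T_{x\mon}$, and it follows that $k_0$ is trivial on $T_\mon$.

We may also assume that the conclusions of Lemma \ref{flat} for $\cD(1,1,1)$, and of Lemma \ref{tame dual} for every moderate $H$, hold on the progression $\{a+q^wn:|n|\leq3M^{37}\}$, with a single trigonometric polynomial there. This follows from Markov's inequality and a union bound over $H=\exp(D^j)$, for a slowly growing range of $j$. Fix such an $a$. After altering $\cD$ by moderate amounts on a negligible set, we may take it to be bounded.

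\emph{Step 2: removing the first three functions.}
Put $J=\lceil\eps^{-16}\rceil$ and $c_*=(6J)!\leq e^D$. The weight
\[
\lambda(v,y)=\frac{\chi(a+v)\,W(a+v-y^2,y)}{\E_v\chi(a+v)}
\]
is a function of the phases $\theta\mon(v,y)$, and its logarithm has Lipschitz constant at most a mild $L_0\geq e^{2D}$. Here all monomials have weighted degree at most $4$, where $v$ has weight $2$ and $y,h$ have weight $1$. Put $L_j=L_0^{j+1}$, and define
\[
\kappa(v,y,h)=Z_1^{-1}\prod_\mon\exp\big(-L_{\deg_h\mon}\|\theta\mon\|\big).
\]
The product is over monomials of weighted degree at most $4$ that involve $h$ and at least one of $v,y$, and $Z_1$ is its integral over the corresponding tori.

By Lemmas \ref{equi} and \ref{gauge}, the set of $h$ with $\|\theta h^j\|\leq1/L_j$ for $1\leq j\leq4$ is substantial. Let $\cH_0$ be its larger half. For now, let $g$ be any moderate integer and $\cH\subseteq\cH_0\cap gq^w\Z$ any substantial set. Write $\mathbf E$ for the average over $v$, $y$ and $h\in\cH$ with weight $\lambda\kappa$. By the weighted form of Lemma \ref{equi}, averaging $\kappa$ over $h\in\cH$ gives $1$, up to a negligible error in $L^1$. The same lemma and Lemma \ref{gauge}(ii) show that
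\begin{equation}\label{narrow}
\mathbf E\|\theta\mon\|\ll D/L_{\deg_h\mon}
\end{equation}
for every such monomial. This also holds for the powers of $h$.

For $i=0,1,2$ and $|j|\leq J$, consider the shift
\[
(v,y,h)\mapsto(v+2jyh+j^2h^2-ijh,\ y+jh,\ h).
\]
These shifts commute, and the $i$th preserves the argument of $f_i$. Each changes a monomial by a combination, with coefficients $O(J^4)$, of monomials of higher degree in $h$. By \eqref{narrow}, it changes the measure defining $\mathbf E$ by $\approx0$ in total variation. Three applications of the Cauchy--Schwarz inequality therefore give, for every bounded real $\phi$,
\begin{equation}\label{vdc}
|\mathbf E(\cD\phi)(a+v)|^8\ll\frac1J+\max_j\Big|\mathbf E\prod_{\iota\in\{0,1\}^3}\phi\big(a+v+2(\iota\cdot j)yh+p_\iota(h)\big)\Big|.
\end{equation}
The maximum is over $j\in[-J,J]^3$ with $\iota\cdot j\neq0$ for all $\iota\neq0$. The $p_\iota$ are integer polynomials without constant term, and $p_0=0$.

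\emph{Step 3: the linearized average.}
Put $s=gq^{w+1}$, let $z$ range over $s[V/s]$, and replace $v$ by $v+z$. This has a negligible effect, and regularity persists because $g$ is moderate. Regard $\lambda\kappa$ as a function of the phases $\theta\mon(v,z,y,h)$. Integrate over its torus each phase that involves $z$ or $y$, except $\theta z$ and $\theta yh$. Denote the result by $\overline w_{v,h}(z,yh)$.

Write $\mathbf E'$ for the average over $v$, $z$, $h\in\cH$ and $t\in s[qM^{20}h/s]$, with weight $\overline w_{v,h}(z,t)$. The logarithm of this weight is a mildly Lipschitz function of $(\theta z,\theta t)$. Hence there is a coarse Bohr measure $\mu_0$ on $s\Z$, with frequency vector $\theta$ and parameters independent of $g$, for which the conditional laws of $z$ and of $t$ are both $\mu_0$-smooth. (For the endpoints, note that by Lemma \ref{gauge} their densities are at most a moderate multiple of $s/V$.) Choose a coarse refinement $\mu$ of $\mu_0$, and let $\omega_1,\omega$ be given by Proposition \ref{linear pattern}.

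Let $\phi$ and $\Delta$ be a residual and a defect of $\cD$ with respect to $\omega$. We claim that $g$ and $\cH$ can be chosen so that, for every choice of $(\beta_z)$,
\begin{equation}\label{linearize}
\mathbf E\,\Phi(a+v,yh,h)\approx\mathbf E'\Phi(a+v+z,t,h)
\end{equation}
whenever $\Phi(u,t,h)$ is one of
\[
1,\qquad\cD(u)\phi(u),\qquad\Delta(u),\qquad\prod_\iota\phi\big(u+2(\iota\cdot j)t+p_\iota(h)\big).
\]

To see this, use the proof of Lemma \ref{residual}(i). For fixed $(v,h)$, it replaces $\Phi(a+v+z,t,h)$ by a moderate trigonometric polynomial in $(z,t)$, with any prescribed substantial error on average over $v$. The frequencies come from Lemma \ref{tame dual} and from the expansion of $\omega$, whose frequency vector is $(\theta/c_*,1/(sc_*))$. They therefore lie in $\Xi+(sc_*)^{-1}\Z$ for a set $\Xi$ of moderate size. Neither $\Xi$ nor the sum of the moduli of the coefficients needs to depend on $g$, $v$, $h$ or $(\beta_z)$.

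For each pair of these frequencies, Lemma \ref{equi}, with $\mathbf v=(v,h)$ and $\mathbf z=(z,y)$, replaces $\lambda\kappa$ by $\overline w_{v,h}(z,yh)$ with negligible error. Expand $\overline w_{v,h}$ into characters and enlarge $\Xi$ accordingly. Lemma \ref{smooth part}, applied to $q^{w+1}\Xi$, now provides $g$ and $\cH$ for which $yh$ may be replaced by $t$. This proves \eqref{linearize}.

\emph{Step 4: the choice of $\beta_z$.}
In the $\mathbf E'$-average of the product of eight functions, shift $t$ by $t'\sim\mu$ and then condition on $(v,h,t)$. We obtain averages of the form in Proposition \ref{linear pattern}. Outside an event of probability $\approx0$, the seven functions with $\iota\neq0$ belong to a tame family that does not depend on the choice of $(\beta_z)$. Let $\cB$ be the class given by that proposition, and choose $(\beta_z)$ by Lemma \ref{residual}(iii), both with accuracy $\eps^{16}$. By \eqref{linearize} and \eqref{vdc}, we have $\mathbf E\,\cD\phi\ll\eps^2$. Finally, \eqref{linearize} and Lemma \ref{residual}(ii) give
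\[
\mathbf E\,\Delta\approx\mathbf E'\Delta\approx\mathbf E'\cD\phi\approx\mathbf E\,\cD\phi\ll\eps^2.
\]
The proposition follows by the Cauchy--Schwarz inequality.
\end{proof}

\section{Three-term progressions with quadratic weights}

Put $\cD_A=\cD(1_A,1_A,1_A)$, $\cD_1=\cD(1,1,1)$, and
\[
\cD_*=\cD(\alpha'-1_A,1,1)+\cD(1,\alpha'-1_A,1)+\cD(1,1,\alpha'-1_A).
\]

\begin{prop}\label{fibre}
Let $\beta$ be a Bohr measure on $s\Z$ as in Proposition \ref{periodic}. There are a multiple $s_1\leq s\exp(D^{2\sqrt K})$ of $s$ and a function $G\colon\Z\to[0,\infty)$ with the following properties.
\begin{enumerate}
\item[(i)] At every point, up to errors $O(\eps(1+\cD_1*\beta))$,
\[
G=\cD_**\beta\qquad\text{and}\qquad\cD_A*\beta\geq\alpha'^3\,\cD_1*\beta-\alpha'^2G.
\]
\item[(ii)] On each progression of difference $s_1^2$ and length at most $2M$, either $G$ vanishes, or it agrees with a cell of complexity $O(D)$ up to a negligible relative error.
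\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: local coordinates.}
Let $\gamma$ be the frequency vector of $\beta$, enlarged to include $\Theta$. For $b$ in the same torus as $\gamma$, write $b^\Theta$ for the components corresponding to $\Theta$. By Lemma \ref{regularize}, choose $s_1$ and $M^{14}\leq M_1\leq M^{15}$ so that $\gamma/8$ is regular for $(s_1^2,M_1^2)$, with torus $T$. Let $\vartheta$ be a point of $T$ nearest to $s_1^2\gamma/8$. We have
\[
\cD(f_0,f_1,f_2)*\beta(u)=\sum_x\E_{y\in Y}W(x,y)\,\beta(u-x-y^2)\prod_{i=0}^2f_i(x+iy).
\]
After discarding a negligible part of $Y$, split the pairs $(x,y)$ into boxes
\[
x=x_*+s_1n,\qquad y=y_*+s_1m,\qquad n,m\in[M_1].
\]
On a box, $x+y^2$ is constant modulo $s$ and varies by a negligible fraction of $V$. So, up to a negligible relative error, $\beta(u-x-y^2)$ is a constant multiple of $\Psi(\gamma(u-x-y^2))$, where $0<\Psi\leq1$ has moderate Lipschitz norm. The sum of these constants over all boxes is a moderate multiple of $|Y|/M_1^2$. We may therefore work on one box, and tolerate additive errors $M_1^2/H_0$ for a sufficiently large moderate $H_0$.

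Put $(r_0,r_1,r_2)=(n,-2(n+m),n+2m)$, so that $r_0+r_1+r_2=0$, and let
\[
(b_0,b_1,b_2)=(2\vartheta r_0^2,-\vartheta r_1^2,2\vartheta r_2^2),\qquad b=b_0+b_1+b_2,\qquad p_i=(r_i,b_i)\in\Z\times T.
\]
Then $8\vartheta n^2=4b_0$, $8\vartheta nm=-3b_0-2b_1-b_2$ and $8\vartheta m^2=2b$. Up to a negligible relative error, the weight on the box is
\begin{equation}\label{weight}
\cV(p_0,p_1,p_2)=1_{\rm box}(r)\,W(p_0,p_1,p_2)\,\Psi\big(\gamma(u-x_*-y_*^2)-2(\ell_0r_0+\ell_1r_1+b)\big).
\end{equation}
Here $\ell_0=s_1(1-2y_*)\gamma/2$ and $\ell_1=-s_1y_*\gamma/2$, and $1_{\rm box}$ includes the condition that $r_1$ is even. The function $\log W$ is mildly Lipschitz in the variables $\zeta r_i$ and $b_i^\Theta$, for some $\zeta\in\T^{O(D)}$. We include $\ell_0^\Theta$ and $\ell_1^\Theta$ in $\zeta$.

Let $L$ be a large mild number, and let $H$ be a large moderate number to be chosen last. On $\Z\times T$ consider the gauge
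\[
|(r,b')|=\|b'^\Theta\|+L^2\|\zeta r\|+H\Big(\dist(\ell_0r,T)+\dist(\ell_1r,T)+\|r/2\|+\frac{|r|}{M_1}\Big).
\]
Let $\omega_0\propto e^{-L^2|\cdot|}$ and $\omega_1\propto e^{-L|\cdot|}$ be probability densities on $\Z\times T$, and let $\omega_2(b')\propto\exp(-L^2\|b'^\Theta\|)$ be one on $T$. By Lemma \ref{equi}, for $j\in\{0,1\}$ and every centre $c$ whose first coordinate is $O(M_1)$,
\begin{equation}\label{mass}
\sum_{r_i}\omega_j(p_i-c)\approx1.
\end{equation}

\emph{Step 2: dense models.}
We have $\dist(s_1\ell_j,T)\leq|y_*|/M_1^2\leq M^{-7}$. Hence the part of the gauge that is multiplied by $H$ varies negligibly on progressions of difference $2s_1$ and length at most $2M$. On each such progression, $r_i\mapsto\omega_0(p_i-c)$ is therefore a cell of complexity $O(D)$, up to a negligible relative error. This is where the rank of $\beta$ is absorbed into the modulus.

Regard $1_A(x+iy)$ as a function $a_i$ of $r_i$, with $a_1=0$ at odd integers. We claim that for each $c$ there is $g_{i,c}\colon\Z\to[0,\alpha']$ such that
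\begin{equation}\label{model}
\Big|\sum_{r_i}\omega_0(p_i-c)\,(a_i-g_{i,c})(r_i)\,e(p(r_i))\Big|\leq\eps\qquad\text{for all quadratic polynomials }p.
\end{equation}
We use the dense model argument of \cite{Gow10,RTTV08}. If no such function exists, the minimax theorem gives a convex combination $\Phi$ of real parts of quadratic phases with $\sum\omega_0\,(a_i\Phi-\alpha'\Phi_+)\geq\eps$. Hence $\sum\omega_0\,(a_i-\alpha')\Phi_+\geq\eps$. By sampling and \eqref{mass}, this holds with $\eps/2$ for an average $\Phi$ of $O(\eps^{-2})$ such functions. Then $\omega_0\,(\Phi_++\eps/4)$ is a cell of complexity $O(D)$ on each of the progressions above, which contradicts \eqref{spread}.

Define $g_i(r_i)=\int\omega_0(p_i-c)g_{i,c}(r_i)\,dc$. These functions take values in $[0,\alpha']$ and do not depend on $u$.

\emph{Step 3: replacing $a_i$ by $g_i$.}
We show that, for all bounded $f_1,f_2$,
\begin{equation}\label{counting}
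\Big|\sum_r\cV\,(a_0-g_0)(r_0)f_1(r_1)f_2(r_2)\Big|\ll\eps\sum_r\cV+\frac{M_1^2}{H_0}.
\end{equation}
The proof for the other two positions is the same, after using $r_0+r_1+r_2=0$ to rewrite $\ell_0r_0+\ell_1r_1$.

For centres $c_0,c_1\in\Z\times T$ with first coordinates $r_0',r_1'$, let $\tau$ be a point of $T$ nearest to $\ell_0(r_0-r_0')+\ell_1(r_1-r_1')$. Insert the partition of unity
\[
\iiint\omega_0(p_0-c_0)\,\omega_1(p_1-c_1)\,\omega_2(b+\tau-c)\,dc\,dc_0\,dc_1=1,
\]
with $g_{0,c_0}$ in place of $g_0$, and put $c_2=(0,c)-c_0-c_1$. We make three replacements.

First, replace $W(p_0,p_1,p_2)$ by $W(c_0,c_1,c_2)$, and replace $\omega_1(p_1-c_1)$ by
\[
\omega_1(p_1-c_1)^{1/2}\,\omega_1(c_2-p_2)^{1/2}.
\]
Note that $c_2-p_2=(p_1-c_1)+(p_0-c_0)-(0,b-c)$, and that $\|\tau^\Theta\|\ll L^{-2}(|p_0-c_0|+|p_1-c_1|)$. So these replacements change the logarithm of the weight by $O(L^{-1/2})$ times the sum of the gauges defining the three densities. By Lemma \ref{gauge}(ii), they cost $O(e^{-D}\sum_r\cV)$.

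Second, evaluate $1_{\rm box}$ at the centres. This costs a moderate multiple of $M_1^2/H$.

Third, put
\[
\Phi(b')=\Psi\big(\gamma(u-x_*-y_*^2)-2(\ell_0r_0'+\ell_1r_1'+b')\big)\,\omega_2(b'-c),\qquad b'\in T.
\]
The product of the factors $\Psi$ and $\omega_2$ is close to $\Phi(b+\tau)$. Approximate $\Phi$ uniformly by a sum $\sum_{k\in\mathcal K}\lambda_ke(k\cdot b')$, where $\mathcal K$ is a moderate set of moderate vectors defining distinct characters of $T$. Since $\Phi\geq0$, we have $|\lambda_k|\leq\int_T\Phi$, up to the accuracy of the approximation. In each character, replace $\tau$ by $\ell_0(r_0-r_0')+\ell_1(r_1-r_1')$. Choosing first the accuracy and then $H$, we make all the additive errors $O(M_1^2/H_0)$.

For fixed centres, what remains is at most $1_{\rm box}W(c_0,c_1,c_2)\max_k|\lambda_k|$ times
\begin{equation}\label{trilinear}
\sum_{k\in\mathcal K}\int_\T\big|\widehat{F_{0,k}}\,\widehat{F_{1,k}}\,\widehat{F_{2,k}}\big|,
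\end{equation}
where $F_{i,k}(r_i)=F_i(r_i)e(k\cdot(b_i+\ell_ir_i))$, with $\ell_2=0$ and
\[
F_0=\omega_0(p_0-c_0)(a_0-g_{0,c_0}),\quad F_1=\omega_1(p_1-c_1)^{1/2}f_1,\quad F_2=\omega_1(c_2-p_2)^{1/2}f_2.
\]
By \eqref{model} and \eqref{mass}, we have $|\widehat{F_{0,k}}|\leq\eps$ and $\|F_1\|_2,\|F_2\|_2\ll1$. Let $S_k$ be the set where $|\widehat{F_{0,k}}|\geq\eps/|\mathcal K|$. By Parseval's identity, the complements of these sets contribute $O(\eps)$ to \eqref{trilinear}, and $M_1|S_k|$ is moderate.

We claim the Bessel inequality
\[
\sum_{k\in\mathcal K}\int_{S_k}|\widehat{F_{i,k}}|^2\ll1\qquad(i=1,2).
\]
The functions $F_i$ are negligible outside $|r|\leq10M_1$. By duality, it suffices to bound
\[
\sum_{|r|\leq10M_1}\Big|\sum_ke(k\cdot(b_i+\ell_ir))\int_{S_k}\varphi_k(\xi)e(\xi r)\,d\xi\Big|^2
\]
when $\sum_k\|\varphi_k\|_2^2=1$. The diagonal terms contribute at most $1$. For $k\neq k'$, the sum over $r$ has a quadratic coefficient that is not major. By Lemma \ref{weyl}(i) it is a negligible multiple of $M_1$, uniformly in the linear coefficient. Since $M_1\|\varphi_k\|_1\|\varphi_{k'}\|_1$ is moderate, the claim follows.

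Thus \eqref{trilinear} is $O(\eps)$. Integrating over the centres gives $O(\eps)$ times the integral of $\cV$ over all $r$ and all $(b_0,b_1,b_2)\in T^3$, up to a tolerable additive error. By Lemma \ref{equi}, applied to the monomials $n^2,nm,m^2$, that integral differs from $\sum_r\cV$ by a negligible multiple of $M_1^2$. This proves \eqref{counting}.

\emph{Step 4: the function $G$.}
Apply \eqref{counting} in each of the three positions, and use the inequality
\[
g_0g_1g_2\geq\alpha'^3-\alpha'^2\sum_i(\alpha'-g_i).
\]
Let $G(u)$ be the total, over $i$ and over the boxes with their constants, of the sums $\sum_r\cV\,(\alpha'-g_i)(r_i)$, modified by integrating the two variables $b_j$, $j\neq i$, over $T$. By Lemma \ref{equi}, with $r_i$ as the outer variable, this modification has a negligible effect. Both assertions in (i) now follow from \eqref{counting}.

Let $u$ and $u'$ lie in a progression of difference $s_1^2$ and length at most $2M$. Then $\gamma(u-u')/2$ is at negligible distance from $T$. In \eqref{weight}, we can compensate for the change from $u$ to $u'$ by translating one of the integrated variables. This alters $W$ by a factor of at most $\exp(e^{O(D)}\|\Theta(u-u')/2\|)$. The same bound therefore holds for the ratio of $G(u)$ and $G(u')$, up to a negligible relative error. Lipschitz extension of $\log G$ gives (ii).
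\end{proof}

\section{Density increment}\label{sec increment}

\begin{proof}[Proof of Theorem \ref{increment}]
Apply Proposition \ref{periodic} to $\cD_A$, $\cD_1$ and the three terms of $\cD_*$. Choose $a\in P$ and $u\in a+q^w[M^{37}]$ with weight $\chi(u)$, and then choose $z$ with probability $\omega(z-u)$. The exceptional $a$ have probability $\approx0$, and the law of $u$ is $\approx$ the measure $\chi$ on $P$. Let $G$ be given by Proposition \ref{fibre} for $\beta=\beta_z$.

Given $(a,z)$, the point $u$ ranges over a progression of difference $s$ with weight $\chi(u)\omega(z-u)$. Split this progression into subprogressions of difference $s_1^2$ and lengths in $[M,2M]$. Since $\omega$ is coarse, Proposition \ref{fibre}(ii) allows us to apply \eqref{spread} to $\chi(u)\omega(z-u)G(u)$ on each of them. Hence
\[
\E\,1_A(u)G(u)\lesssim\alpha'\,\E\,G(u).
\]
By Propositions \ref{fibre}(i) and \ref{periodic}, and by Lemma \ref{flat},
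\[
\E\,G(u)=\E_P\chi\cD_*+O(\eps)=3(\alpha'-\E_P\chi1_A)+O(\eps)\leq0.3\alpha+O(\eps).
\]
As $A$ contains no configuration with $y>0$, the function $1_A\cD_A$ vanishes identically. The same three results now give
\begin{align*}
0=\E\,1_A(u)\cD_A(u)&=\E\,1_A(u)\,(\cD_A*\beta_z)(u)+O(\eps)\\
&\geq\alpha'^3\,\E\,1_A(u)-\alpha'^2\,\E\,1_A(u)G(u)-O(\eps)\\
&\geq0.7\alpha'^3\alpha-O(\eps).
\end{align*}
The constant in the last error term is absolute. Taking $\eps$ to be a sufficiently large fixed power of $\alpha/2$, we reach a contradiction.
\end{proof}

\section{Proof of the main theorem from the density increment}

\begin{proof}[Proof of Theorem \ref{main}]
Let $A\subseteq[N]$ have density $\alpha>0$ and contain no configuration $x,x+y,x+2y,x+y^2$ with $y\neq0$. Start with the constant cell on $[N]$, which has complexity $D_0=(2/\alpha)^C$, and apply Theorem \ref{increment} for as long as its hypothesis on the length holds.

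After $i$ steps, $A$ has density at least $1.1^i\alpha$ with respect to a cell of complexity $D_i=C^iD_0$, on a progression of difference $q_i$ and length $N_i$, where $q_0=1$ and
\[
\log q_{i+1}\leq C\log q_i+D_i^C,\qquad\log N_i\geq C^{-i}\log N.
\]
Densities cannot exceed $1$, so the process stops at some $i\ll\log(2/\alpha)$. At that point $\log N_i<C(\log q_i+D_i^C)$. Each of $C^i$, $D_i$ and $\log q_i$ is at most $(2/\alpha)^{O(1)}$. Therefore $\log N\leq(2/\alpha)^{O(1)}$, which is the required bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AR94} N.~Alon and Y.~Roichman, \emph{Random Cayley graphs and expanders}, Random Structures Algorithms \textbf{5} (1994), 271--284.

\bibitem{AS25} D.~Altman and M.~Sawhney, \emph{On polynomial progressions via transference}, arXiv:2506.13010.

\bibitem{Beh46} F.~A.~Behrend, \emph{On sets of integers which contain no three terms in arithmetical progression}, Proc. Nat. Acad. Sci. U.S.A. \textbf{32} (1946), 331--332.

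\bibitem{BL96} V.~Bergelson and A.~Leibman, \emph{Polynomial extensions of van der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. \textbf{9} (1996), 725--753.

\bibitem{Bou99} J.~Bourgain, \emph{On triples in arithmetic progression}, Geom. Funct. Anal. \textbf{9} (1999), 968--984.

\bibitem{BGS26} B.~Bychawski, B.~G\l owacki and I.~Spyrydonov, \emph{Further bounds in the polynomial Szemer\'edi theorem}, arXiv:2610.12032.

\bibitem{CS10} E.~Croot and O.~Sisask, \emph{A probabilistic technique for finding almost-periods of convolutions}, Geom. Funct. Anal. \textbf{20} (2010), 1367--1396.

\bibitem{Gow01} W.~T.~Gowers, \emph{Arithmetic progressions in sparse sets}, Current Developments in Mathematics 2000, International Press, 2001, 149--196.

\bibitem{Gow10} W.~T.~Gowers, \emph{Decompositions, approximate structure, transference, and the Hahn--Banach theorem}, Bull. Lond. Math. Soc. \textbf{42} (2010), 573--606.

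\bibitem{GT12} B.~Green and T.~Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. (2) \textbf{175} (2012), 465--540.

\bibitem{GT17} B.~Green and T.~Tao, \emph{New bounds for Szemer\'edi's theorem, III: a polylogarithmic bound for $r_4(N)$}, Mathematika \textbf{63} (2017), 944--1040.

\bibitem{HB87} D.~R.~Heath-Brown, \emph{Integer sets containing no arithmetic progressions}, J. London Math. Soc. (2) \textbf{35} (1987), 385--394.

\bibitem{KKL24} N.~Kravitz, B.~Kuca and J.~Leng, \emph{Quantitative concatenation for polynomial box norms}, arXiv:2407.08636.

\bibitem{Kuc21} B.~Kuca, \emph{True complexity of polynomial progressions in finite fields}, Proc. Edinb. Math. Soc. (2) \textbf{64} (2021), 448--500.

\bibitem{Len22} J.~Leng, \emph{A quantitative bound for Szemer\'edi's theorem for a complexity one polynomial progression over $\Z/N\Z$}, Discrete Anal. (2024).

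\bibitem{Len23} J.~Leng, \emph{Efficient equidistribution of nilsequences}, arXiv:2312.10772.

\bibitem{LSS24} J.~Leng, A.~Sah and M.~Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17994.

\bibitem{Man21} F.~Manners, \emph{True complexity and iterated Cauchy--Schwarz}, arXiv:2109.05731.

\bibitem{OAI26} OpenAI, \emph{Quasipolynomial bounds for arithmetic progressions}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{Pel20} S.~Peluse, \emph{Bounds for sets with no polynomial progressions}, Forum Math. Pi \textbf{8} (2020), e16.

\bibitem{PP22} S.~Peluse and S.~Prendiville, \emph{A polylogarithmic bound in the nonlinear Roth theorem}, Int. Math. Res. Not. IMRN (2022), 5658--5684.

\bibitem{PP24} S.~Peluse and S.~Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. \textbf{238} (2024), 865--903.

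\bibitem{PSS23} S.~Peluse, A.~Sah and M.~Sawhney, \emph{Effective bounds for Roth's theorem with shifted square common difference}, arXiv:2309.08359.

\bibitem{Pre17} S.~Prendiville, \emph{Quantitative bounds in the polynomial Szemer\'edi theorem: the homogeneous case}, Discrete Anal. (2017), Paper No.~5.

\bibitem{RTTV08} O.~Reingold, L.~Trevisan, M.~Tulsiani and S.~Vadhan, \emph{Dense subsets of pseudorandom sets}, Proc. 49th IEEE FOCS (2008), 76--85.

\bibitem{SW25} X.~Shao and M.~Wang, \emph{Quantitative bounds in a popular polynomial Szemer\'edi theorem}, Proc. Roy. Soc. Edinburgh Sect. A (2025).

\bibitem{Sze90} E.~Szemer\'edi, \emph{Integer sets containing no arithmetic progressions}, Acta Math. Hungar. \textbf{56} (1990), 155--158.

\end{thebibliography}

\end{document}
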